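# The BNS invariants of finitely presented groups are exactly the effectively open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which subsets of a sphere occur as the Bieri–Neumann–Strebel invariant of a finitely presented group. They are exactly the computably enumerable unions of open rational polyhedra, and each is realised by a torsion-free hyperbolic group. In particular, the invariant of a finitely presented group need not be polyhedral and can have infinitely many components. The same characterisation holds for each higher invariant $\Sigma^m$, with examples of type F.

## 1. Introduction

The invariant $\Sigma^1(G)$ of Bieri, Neumann and Strebel [BNS] is an open subset of the character sphere of a finitely generated group $G$. Its higher analogues $\Sigma^m(G)$ are defined for groups of type $F_m$ [BR]. The kernel of an epimorphism $\chi\colon G\to\mathbb Z$ is of type $F_m$ if and only if $[\chi]$ and $[-\chi]$ both lie in $\Sigma^m(G)$. This paper solves the realisation problem:

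> Which subsets of $S^{n-1}$ are BNS invariants of finitely presented groups? In particular, must they be polyhedral?

### Previous results

The invariant $\Sigma^1$ is rationally polyhedral for many classes of groups:

- metabelian groups [BGr];
- 3-manifold groups, by Thurston's theorem and [BNS];
- one-relator groups [Br];
- Kähler groups [De];
- free-by-cyclic groups and agrarian groups of deficiency one [Ki].

Conversely, every closed rational polyhedral set is the complement of $\Sigma^1$ for some finitely presented group; see [BGH, Appendix C].

Rationality can fail. There are finitely presented groups of piecewise linear homeomorphisms for which the complement of $\Sigma^1$ consists of two irrational points [BNS, §8]. Spahn and Zaremsky [SZ] computed all the $\Sigma^m$ for one such group, the Stein group $F_{2,3}$. The complements are two irrational points for $m=1$ and the arc joining them for $m\geq2$. It is also known that no algorithm computes $\Sigma^1$ from a finite presentation [CDKV].

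All these examples are polyhedral; the introduction of [Ki] gives a survey. To my knowledge, no finitely presented group was previously known to have a non-polyhedral $\Sigma^m$, or a $\Sigma^m$ with infinitely many components.

### New results

Fix $n\ge1$ and regard $\chi\in S^{n-1}$ as a linear functional on $\mathbb R^n$. If $G$ has first Betti number $n$, a basis of $G_{\rm ab}$ modulo torsion identifies its character sphere with $S^{n-1}$. For a finite set $F\subset\mathbb Z^n$ put
$$O(F)=\{\chi\in S^{n-1}:\chi(q)>0\text{ for all }q\in F\}.$$
These sets form a basis of the topology. A set $U\subseteq S^{n-1}$ is **effectively open** if $U=\bigcup_i O(F_i)$ for a computable sequence $F_1,F_2,\dots$ of finite sets. This notion does not depend on the basis of $\mathbb Z^n$.

**Theorem A.** *For $U\subseteq S^{n-1}$ the following are equivalent.*

1. *$U$ is effectively open.*
2. *$U=\Sigma^1(G)$ for a finitely generated, recursively presented group $G$ with $b_1(G)=n$.*
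3. *$U=\Sigma^1(G)$ for a finitely presented group $G$ with $G_{\rm ab}\cong\mathbb Z^n$.*
4. *$U=\Sigma^1(G)$ for a hyperbolic, virtually special group $G$ that has $G_{\rm ab}\cong\mathbb Z^n$ and a finite 2-dimensional classifying space.*

A group is *of type F* if it has a finite classifying space.

**Theorem B.** *Let $m\geq2$. If $G$ is of type $F_m$, then $\Sigma^m(G)$ is effectively open. Conversely, every effectively open subset of $S^{n-1}$ equals $\Sigma^m(G)$ for some group $G$ of type F with $G_{\rm ab}\cong\mathbb Z^n$.*

*More generally, let $1\le k\le d$ and let $U_1\supseteq\dots\supseteq U_k$ be effectively open. There is a group $G$ of type F with $G_{\rm ab}\cong\mathbb Z^n$ and*
$$\Sigma^d(G)=S^{n-1},\qquad \Sigma^{d+j}(G)=U_j\quad(1\le j\le k),\qquad \Sigma^{d+k+1}(G)=\varnothing .$$

**Corollary C.** *Fix $m\ge1$. Each of the following occurs for some group $G$ of type F, which can be taken hyperbolic when $m=1$.*

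- *(a) $G_{\rm ab}=\mathbb Z^2$ and the complement of $\Sigma^m(G)$ is a Cantor set.*
- *(b) $G_{\rm ab}=\mathbb Z^3$ and $\Sigma^m(G)$ is the round disc $\{\chi_3>(\chi_1^2+\chi_2^2)^{1/2}\}$.*
- *(c) $G_{\rm ab}=\mathbb Z^2$ and every epimorphism $G\to\mathbb Z$ has kernel of type $F_m$, but $\Sigma^m(G)$ has measure less than a prescribed $\varepsilon>0$.*
- *(d) $G_{\rm ab}=\mathbb Z^2$, and the set of $j\in\mathbb N$ for which the character $(1,j)$ has kernel of type $F_m$ is a prescribed computably enumerable set $A$.*

By (d), there is a single hyperbolic group for which it is undecidable which maps to $\mathbb Z$ have finitely generated kernel.

### The idea

The starting point is the mechanism in [SZ]. The germ group $\mathbb Z^2$ of $F_{2,3}$ at $0$ moves the finitely presented subgroup $F_{2,3}[\frac12,1]$ through a family of nested conjugates. This produces ascending HNN extensions, and hence finiteness properties. The nesting is governed by one irrational character, the logarithm of the slope, and this is the only exceptional character of the germ group.

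In logarithmic coordinates, the germ group translates a half-line by that character. We use a whole family of half-lines $C\times[0,\infty)$, where $C$ is a closed set of characters and the half-line over $\psi$ is translated by $\psi$. The covering relations among the translates determine $C$. We record these relations as identities between idempotents in a finitely presented ring. The Steinberg group of this ring then serves as the base of an $n$-fold ascending HNN extension.

The form of the answer was suggested by the Guillon–Zinoviadis theorem on non-expansive directions of subshifts of finite type [Zi]. For another use of ring embeddings and elementary matrices to build finitely presented groups, see [CK].

The construction uses two published theorems.

**Theorem 1.1** (Belyaev [Be]). *A finitely generated associative $\mathbb F_2$-algebra with a computably enumerable set of defining relations embeds in a finitely presented associative $\mathbb F_2$-algebra.*

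For a unital ring $R$, the Steinberg group $\mathrm{St}_5(R)$ has generators $x_{\alpha\beta}(r)$, where $r\in R$ and $1\le\alpha\ne\beta\le5$. Its relations are
$$
\begin{aligned}
x_{\alpha\beta}(r)x_{\alpha\beta}(r')&=x_{\alpha\beta}(r+r'),\\
[x_{\alpha\gamma}(r),x_{\gamma\beta}(r')]&=x_{\alpha\beta}(rr')&&(\alpha\neq\beta),\\
[x_{\alpha\beta}(r),x_{\gamma\delta}(r')]&=1&&(\beta\ne\gamma,\ \alpha\ne\delta).
\end{aligned}
$$
It is perfect, and sending generators to elementary matrices defines a homomorphism to $\mathrm{GL}_5(R)$.

**Theorem 1.2** (Krstić–McCool [KM]). *If $R$ is a finitely presented unital ring, then $\mathrm{St}_5(R)$ is finitely presented.*

**Conventions.** We take $0\in\mathbb N$. When an epimorphism $\pi\colon G\to\mathbb Z^n$ is fixed, we also write $\chi$ for $\chi\circ\pi$ and for its class in the character sphere.

## 2. The invariants are effectively open

Let $G$ be of type $F_m$, with an epimorphism $\pi\colon G\to\mathbb Z^n$. Choose an $(m-1)$-connected simplicial complex $X$ of dimension at most $m$ with a free, cocompact, simplicial $G$-action. Choose a $\pi$-equivariant map $h\colon X\to\mathbb R^n$ that is integral on vertices and affine on simplices. For a given $\chi$, put $X_r=\{x:\chi h(x)\ge r\}$.

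By definition, $\chi\in\Sigma^m(G)$ if there is $\lambda\ge0$ such that every map $S^i\to X_r$, for $r\in\mathbb R$ and $0\le i<m$, extends to a map $D^{i+1}\to X_{r-\lambda}$. For $m=1$ this is equivalent to connectedness of the subgraph of a Cayley graph spanned by $\{g:\chi(g)\geq0\}$. We let $\Sigma^0(G)$ be the whole sphere.

The next criterion goes back to Bieri and Renz. We include a proof in the form we need.

**Lemma 2.1.** *We have $\chi\in\Sigma^m(G)$ if and only if there is a continuous equivariant map $f\colon X\to X$ with $\chi h(f(x))>\chi h(x)$ for all $x$.*

*Proof.* Call $\chi h$ the height, and let $c$ bound its variation on a simplex.

Suppose $\chi\in\Sigma^m(G)$. Choose $g\in G$ with $\chi(g)>c+m\lambda$. Put $f(v)=gv$ on orbit representatives of vertices, and extend equivariantly. Now extend over one orbit of simplices at a time, sending an $i$-simplex $\sigma$ to height at least $\min_\sigma\chi h+\chi(g)-i\lambda$. The resulting map raises height everywhere.

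Conversely, suppose $f$ is given. By cocompactness it raises height by at least some $\delta>0$. Since $X$ is $(m-1)$-connected, the inclusion of $X^{(m-1)}$ is equivariantly homotopic to the restriction of $f$. This homotopy lowers height by at most some $\mu$. Composing it with powers of $f$ and concatenating gives, for every $j$, a homotopy from the inclusion to $f^j$ that also lowers height by at most $\mu$.

A sphere of dimension less than $m$ in $X_r$ can be moved into $X^{(m-1)}$ within $X_{r-c}$. It then bounds a disc in $X$, and the image of that disc under $f^j$ lies in $X_r$ for large $j$. So $\lambda=c+\mu$ works. ∎

**Proposition 2.2.** *If $G$ is also recursively presented, then $\{\chi\in S^{n-1}:\chi\in\Sigma^m(G)\}$ is effectively open.*

*Proof.* By equivariant simplicial approximation, the map in Lemma 2.1 can be taken to be a simplicial map $f\colon\mathrm{sd}^aX\to\mathrm{sd}^bX$ between iterated barycentric subdivisions. Indeed, it suffices to choose $b$ so that height varies by less than $\delta$ on each simplex of $\mathrm{sd}^bX$, and then to choose $a$ large.

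For such an $f$, the vectors $h(f(v))-h(v)$, with $v$ a vertex of $\mathrm{sd}^aX$, form a finite subset of $\mathbb Q^n$. Clear denominators to obtain $F_f\subset\mathbb Z^n$. Since $h\circ f-h$ is affine on simplices, $f$ raises the height $\chi h$ exactly when $\chi\in O(F_f)$. The set in question is therefore $\bigcup_f O(F_f)$, and it remains to enumerate the maps $f$.

The complex $X$ is described by finite data: orbit representatives of simplices, and an expression for each of their faces as a translate of a representative by a word in the generators. The corresponding data for subdivisions can be computed from these.

An equivariant vertex map is specified by finitely many words and representatives, from which $F_f$ is computable. It is simplicial if and only if the vertices of each representative simplex map into some translate of a representative simplex. When this holds, it is witnessed by finitely many equalities between words in $G$. True equalities can be enumerated because $G$ is recursively presented. ∎

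This proves (2)⇒(1) in Theorem A. It also proves the first assertion of Theorem B, since groups of type $F_2$ are finitely presented.

## 3. Realisation by finitely presented groups

In a semidirect product $N\rtimes\mathbb Z^n$, write $z^q=z_1^{q_1}\cdots z_n^{q_n}$ for the element $q\in\mathbb Z^n$. For $K\le N$ put $K_q=z^qKz^{-q}$.

**Lemma 3.1.** *Let $G=N\rtimes\mathbb Z^n$. Suppose that $K\le N$ is finitely generated and that the subgroups $K_q$ generate $N$. Then*
$$\chi\in\Sigma^1(G)\iff K\le\langle K_q:\chi(q)>0\rangle .$$

*Proof.* Put $N_r=\langle K_q:\chi(q)\ge r\rangle$. Use the Cayley graph given by the $z_i$ and a finite generating set of $K$.

For $y\in N$, the set $\{yz^q:\chi(q)\ge0\}$ spans a connected subgraph: to travel between two of its points, make the steps that increase $\chi$ first. An edge labelled $x\in K$ joins $yz^q$ to $y(z^qxz^{-q})z^q$. Hence the component of $1$ in $\{\chi\geq0\}$ is
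$$\{yz^q:y\in N_0,\ \chi(q)\ge0\}.$$
So $\chi\in\Sigma^1(G)$ if and only if $N=N_0$.

If $N=N_0$, conjugating by some $z^p$ with $\chi(p)>0$ gives $K\le N=N_{\chi(p)}$.

Conversely, the stated inclusion and finite generation give $K\le N_\delta$ for some $\delta>0$. Then $K_q\le N_{\chi(q)+\delta}$ for all $q$, so $N_r=N_{r+\delta}$ for all $r$. As $N=\bigcup_rN_r$, it follows that $N=N_0$. ∎

Fix an effectively open set $U$. We first treat one orthant. Let
$$\Delta=\{\psi\in S^{n-1}:\psi_1,\dots,\psi_n\ge0\},\qquad C=\Delta\setminus U .$$

### 3.1. The ring

Let $p\in\mathbb N^n$, and let $F\subset\mathbb N^n$ be finite and nonempty. Say that $F$ **covers** $p$ if for every $\psi\in C$ there is $q\in F$ with $\psi(q)<\psi(p)$.

**Lemma 3.2.** *The set of pairs $(F,p)$ such that $F$ covers $p$ is computably enumerable.*

*Proof.* Write $U=\bigcup_iO(F_i)$ with $(F_i)$ computable. By compactness of $\Delta$, the set $F$ covers $p$ if and only if, for some $l$,
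$$\Delta\subseteq\bigcup_{i\le l}O(F_i)\ \cup\ \bigcup_{q\in F}O(\{p-q\}).$$
For each $l$ this is a first-order statement about the real field, and so is decidable. ∎

Let $R_0$ be the unital $\mathbb F_2$-algebra with generators $s_1,\dots,s_n,t_1,\dots,t_n$ and the following relations. For $q\in\mathbb N^n$ we write $s^q=\prod s_i^{q_i}$, $t^q=\prod t_i^{q_i}$ and $e_q=s^qt^q$.

- **(R1)** $s_is_j=s_js_i$, $\ t_it_j=t_jt_i$ and $t_is_i=1$, for all $i,j$.
- **(R2)** $e_pe_q=e_qe_p$, for all $p,q\in\mathbb N^n$.
- **(R3)** $e_p\prod_{q\in F}(1-e_q)=0$, whenever $F$ covers $p$.

By (R1) we have $t^qs^q=1$, so each $e_q$ is idempotent.

**Lemma 3.3.** *Let $\chi\in C$, and let $p,a_1,\dots,a_l\in\mathbb N^n$ satisfy $\chi(a_j)>\chi(p)$ for all $j$. Then $e_p\prod_j(1-e_{a_j})\ne0$ in $R_0$.*

*Proof.* On the vector space of all functions $w\colon C\times[0,\infty)\to\mathbb F_2$, define
$$(t_iw)(\psi,y)=w(\psi,y+\psi_i),\qquad
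(s_iw)(\psi,y)=\begin{cases}w(\psi,y-\psi_i)&\text{if }y\ge\psi_i,\\0&\text{if }y<\psi_i.\end{cases}$$
These operators satisfy (R1). The element $e_q$ acts as multiplication by the indicator function of $\{(\psi,y):y\ge\psi(q)\}$, so (R2) holds. If $F$ covers $p$ and $y\geq\psi(p)$, then $y\geq\psi(q)$ for some $q\in F$, so (R3) holds.

In this representation of $R_0$, the element $e_p\prod_j(1-e_{a_j})$ acts as multiplication by a function whose value at $(\chi,\chi(p))$ is $1$. ∎

**Lemma 3.4.** *The algebra $R_0$ embeds unitally in a finitely presented unital ring $R$.*

*Proof.* By Lemma 3.2 and Theorem 1.1, there is an embedding $\eta$ of $R_0$ in a finitely presented $\mathbb F_2$-algebra $R$. After adjoining an identity if necessary, $R$ is a finitely presented unital ring.

To make the embedding unital, use the homomorphism $\epsilon\colon R_0\to\mathbb F_2$ sending every $s_i$ and $t_i$ to $1$. It respects (R3) because $F$ is nonempty. The map
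$$r\longmapsto\eta(r)+\epsilon(r)(1-\eta(1))$$
is a unital ring homomorphism. It is injective, since multiplying by $\eta(1)$ recovers $\eta(r)$. ∎

From now on we regard $R_0$ as a subring of $R$.

### 3.2. The group

Put $B=\mathrm{St}_5(R)$. This group is perfect, and it is finitely presented by Theorem 1.2.

For $q\in\mathbb N^n$, the map $r\mapsto s^qrt^q$ is additive and multiplicative, with image $e_qRe_q$. The Steinberg relations do not involve the identity of $R$, so this map induces an endomorphism
$$\varphi_q\colon B\to B,\qquad x_{\alpha\beta}(r)\mapsto x_{\alpha\beta}(s^qrt^q).$$
We have $\varphi_p\varphi_q=\varphi_{p+q}$ and
$$\varphi_q(B)=\langle x_{\alpha\beta}(r):r\in e_qRe_q,\ \alpha\neq\beta\rangle .$$

The next two lemmas show that these subgroups reflect the covering relation.

**Lemma 3.5.** *If $F$ covers $p$, then $\varphi_p(B)\le\langle\varphi_a(B):a\in F\rangle$.*

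*Proof.* Write $F=\{a_1,\dots,a_l\}$ and put
$$f_j=e_pe_{a_j}\prod_{i<j}(1-e_{a_i}).$$
By (R3), $e_p=\sum_jf_j$. By (R2), $f_j=e_{a_j}f_j=f_je_{a_j}$. Every $r\in e_pRe_p$ equals $\sum_{i,j}f_irf_j$, and so is a sum of elements of the sets $e_aRe_b$ with $a,b\in F$.

It therefore suffices to treat $x_{\alpha\beta}(r)$ with $r\in e_aRe_b$. Put
$$r'=r\,s^bt^{a+b},\qquad r''=s^{a+b}t^b .$$
Then $r'r''=re_b=r$. Relation (R1) gives
$$t^{a+b}e_a=t^{a+b},\qquad e_bs^{a+b}=s^{a+b},\qquad t^be_b=t^b.$$
Hence $r'\in e_aRe_a$ and $r''\in e_bRe_b$. For any $\gamma\notin\{\alpha,\beta\}$ we obtain
$$x_{\alpha\beta}(r)=[x_{\alpha\gamma}(r'),x_{\gamma\beta}(r'')]\in\langle\varphi_a(B),\varphi_b(B)\rangle .\qquad ∎$$

**Lemma 3.6.** *Let $\chi\in C$, and let $p,a_1,\dots,a_l\in\mathbb N^n$ satisfy $\chi(a_j)>\chi(p)$ for all $j$. Then*
$$x_{12}(e_p)\notin\langle\varphi_{a_1}(B),\dots,\varphi_{a_l}(B)\rangle .$$

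*Proof.* Let $f=e_p\prod_j(1-e_{a_j})$. By Lemma 3.3, $f\ne0$. By (R2), $fe_p=f$ and $fe_{a_j}=0$ for all $j$.

The matrices $M\in\mathrm{GL}_5(R)$ with $(fI)M=fI$ form a subgroup. It contains every elementary matrix whose off-diagonal entry lies in some $e_{a_j}Re_{a_j}$. So it contains the image of each $\varphi_{a_j}(B)$.

If $M$ is the image of $x_{12}(e_p)$, then the $(1,2)$-entry of $(fI)M$ is $f\ne0$. So this $M$ is not in the subgroup. ∎

Take one copy of $B$ for each $q\in\mathbb Z^n$. Whenever $q-p\in\mathbb N^n$, map the $q$-th copy to the $p$-th by $\varphi_{q-p}$. Let $N$ be the direct limit of this directed system, with canonical maps $\iota_q\colon B\to N$. Thus $\iota_q=\iota_p\varphi_{q-p}$.

Let $\mathbb Z^n$ act on $N$ by $z^p\iota_q(b)z^{-p}=\iota_{p+q}(b)$. Put
$$G_C=N\rtimes\mathbb Z^n,\qquad K=\iota_0(B).$$
Then $K_q=\iota_q(B)$, and $N=\bigcup_qK_q$ is perfect. We do not need the maps $\varphi_q$ to be injective.

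**Proposition 3.7.** *The group $G_C$ is finitely presented, its abelianisation is $\mathbb Z^n$, and $\Sigma^1(G_C)=S^{n-1}\setminus C$.*

*Proof.* The abelianisation is $\mathbb Z^n$ because $N$ is perfect.

*Finite presentation.* Let $Y$ be a finite generating set of $B$, and let $\phi_i$ be the endomorphism $\varphi_q$ for $q$ the $i$-th basis vector. The finitely presented group
$$\widehat G=\langle B,z_1,\dots,z_n\mid [z_i,z_j]=1,\ \ z_iyz_i^{-1}=\phi_i(y)\ \ (y\in Y,\ 1\le i,j\le n)\rangle$$
maps to $G_C$ by $b\mapsto\iota_0(b)$ and $z_i\mapsto z_i$. In $\widehat G$ we have $z^qbz^{-q}=\varphi_q(b)$ for all $b\in B$ and $q\in\mathbb N^n$. So the maps $b\mapsto z^qbz^{-q}$, for $q\in\mathbb Z^n$, are compatible with the directed system. They define a $\mathbb Z^n$-equivariant map $N\to\widehat G$, which extends to an inverse $G_C\to\widehat G$.

*Characters outside $C$.* Let $\chi\in S^{n-1}\setminus C$. For each $\psi\in C$, the open cone $\{v:\chi(v)>0>\psi(v)\}$ contains the vector $\chi-\psi$, and hence contains a lattice point. By compactness of $C$, there is a finite nonempty set $E\subset\{q\in\mathbb Z^n:\chi(q)>0\}$ such that each $\psi\in C$ is negative on some element of $E$.

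Choose $p\in\mathbb N^n$ with $p+E\subset\mathbb N^n$. Then $p+E$ covers $p$. Applying $\iota_{-p}$ to the inclusion in Lemma 3.5 gives $K\le\langle K_q:q\in E\rangle$. By Lemma 3.1, $\chi\in\Sigma^1(G_C)$.

*Characters in $C$.* Suppose that $\chi\in C$ lies in $\Sigma^1(G_C)$. By Lemma 3.1 there is an equation
$$\iota_0(x_{12}(1))=\iota_{q_1}(b_1)\cdots\iota_{q_l}(b_l)$$
with $b_j\in B$ and $\chi(q_j)>0$. An equation in a direct limit holds at some stage. So there is $p\in\mathbb N^n$, with every $p+q_j\in\mathbb N^n$, such that
$$x_{12}(e_p)=\varphi_{p+q_1}(b_1)\cdots\varphi_{p+q_l}(b_l)\quad\text{in }B.$$
This contradicts Lemma 3.6. ∎

### 3.3. Proof of (1)⇒(3) in Theorem A

Write $S^{n-1}\setminus U=C_1\cup\dots\cup C_{2^n}$, where the $C_j$ are its intersections with the closed orthants. After changing signs of coordinates, Proposition 3.7 applies to each $C_j$. It gives finitely presented groups $N^{(j)}\rtimes\mathbb Z^n$ with invariant $S^{n-1}\setminus C_j$. Each $N^{(j)}$ is perfect and has a subgroup $K^{(j)}$ as in Lemma 3.1.

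Put
$$N=N^{(1)}*\dots*N^{(2^n)},\qquad G=N\rtimes\mathbb Z^n,\qquad K=\langle K^{(1)},\dots,K^{(2^n)}\rangle .$$
The group $G$ is the amalgam of the groups $N^{(j)}\rtimes\mathbb Z^n$ over $\mathbb Z^n$, so it is finitely presented. Since $N$ is perfect, $G_{\rm ab}=\mathbb Z^n$.

If the inclusion in Lemma 3.1 holds for every $K^{(j)}$, then it holds for $K$. The converse follows by applying the equivariant retractions $N\to N^{(j)}$. Hence
$$\Sigma^1(G)=\bigcap_j(S^{n-1}\setminus C_j)=U.\qquad ∎$$

## 4. Hyperbolic examples

We use the construction of Rips [Ri], arranged so that it preserves the abelianisation.

**Proposition 4.1.** *For every finitely presented group $G$ there is an epimorphism $H\to G$ that induces an isomorphism of abelianisations and identifies $\Sigma^1(H)$ with $\Sigma^1(G)$. Here $H$ is hyperbolic and virtually special, and has a finite 2-dimensional classifying space of positive Euler characteristic.*

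*Proof.* Let $G=\langle x_1,\dots,x_r\mid\rho_1,\dots,\rho_s\rangle$, with the $\rho_j$ nonempty and reduced. Take new letters $a,b$. Let $u_1,\dots,u_T$, where $T=s+4r+2$, be the words
$$\rho_j,\qquad x_i^{\pm1}a\,x_i^{\mp1},\qquad x_i^{\pm1}b\,x_i^{\mp1},\qquad a,\qquad b^{-1}.$$
For a large integer $M$ put
$$W_k=\prod_{l=kM+1}^{(k+1)M}a^lb^la^{-l}b^{-l},\qquad
H=\langle x_1,\dots,x_r,a,b\mid u_1W_1,\dots,u_TW_T\rangle .$$

The relators are cyclically reduced and have length at least $4M^2$. For $l\geq 1$, the word $ab^la^{-1}$ occurs in at most one position among all the cyclic relators and their inverses. So no relator is a proper power, and no piece contains a whole block $a^lb^la^{-l}b^{-l}$ or its inverse. Pieces therefore have length at most $8(T+1)M+\max_k|u_k|$.

For large $M$ the presentation thus satisfies $C'(1/6)$. So $H$ is hyperbolic and its presentation complex is aspherical. This complex has Euler characteristic $1-(r+2)+T=1+3r+s>0$. The group $H$ is cocompactly cubulated by [Wi], and hence virtually special by [Ag].

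The subgroup $L=\langle a,b\rangle$ is normal, and $H/L=G$. The last two relators show that $L\le[H,H]$, so $H_{\rm ab}=G_{\rm ab}$.

Finally, fix a character $\chi$. Paths in the part $\{\chi\ge0\}$ of the Cayley graph of $H$ project to such paths for $G$, and such paths for $G$ lift to $H$. Each coset of $L$ is connected by $a$- and $b$-edges, along which $\chi$ is constant. So one of the two subgraphs is connected if and only if the other is. ∎

This proves (3)⇒(4). The implication (4)⇒(2) is immediate, so **Theorem A is proved**.

## 5. The higher invariants

All groups in this section are of type F. We use the homological invariants $\Sigma^m(G;\mathbb Q)$ of [BR]. We also use the Novikov ring $\Lambda_\chi(G)$, which consists of the formal sums $\sum c_gg$ with $c_g\in\mathbb Q$ whose support meets each set $\{\chi\le r\}$ in a finite set.

We need four known facts.

- **(F1)** $\Sigma^m(G)\subseteq\Sigma^m(G;\mathbb Q)$, with equality for $m=1$ [BR].
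- **(F2)** $\chi\in\Sigma^m(G;\mathbb Q)$ if and only if $H_i(G;\Lambda_\chi(G))=0$ for all $i\le m$. This is Sikorav's theorem; see [Fi, Theorem 5.3].
- **(F3)** Let $d(\chi)$ be the least $m$ with $\chi\notin\Sigma^m(G)$, and define $d_{\mathbb Q}(\chi)$ in the same way using $\Sigma^m(G;\mathbb Q)$. If $\chi_1,\chi_2$ are nonzero characters of $G_1,G_2$, then on $G_1\times G_2$ we have
$$d(\chi_1+\chi_2)\ge d(\chi_1)+d(\chi_2),\qquad d_{\mathbb Q}(\chi_1+\chi_2)=d_{\mathbb Q}(\chi_1)+d_{\mathbb Q}(\chi_2).$$
These are Meinert's inequality and the Bieri–Geoghegan product formula [BG, Theorems 1.2 and 1.3].
- **(F4)** Let $G=P*_HP'$ and suppose $\chi|_H\ne0$. If the restrictions of $\chi$ lie in $\Sigma^m(P)$, $\Sigma^m(P')$ and $\Sigma^{m-1}(H)$, then $\chi\in\Sigma^m(G)$. This is Meinert's theorem [MMV, Theorem 3.2] applied to the Bass–Serre tree.

By (F1) we always have $d(\chi)\le d_{\mathbb Q}(\chi)$. Say that $\chi$ has **depth** $\ell$ if both numbers equal $\ell$. By (F3), if $\chi_1$ and $\chi_2$ have depths $\ell_1$ and $\ell_2$, then $\chi_1+\chi_2$ has depth $\ell_1+\ell_2$.

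**Lemma 5.1.** *For every effectively open $U\subseteq S^{n-1}$ there is a group $H$ of type F with $H_{\rm ab}=\mathbb Z^n$, such that characters in $U$ have depth $2$ and all others have depth $1$.*

*Proof.* Take the group $H$ with $\Sigma^1(H)=U$ supplied by Section 3 and Proposition 4.1. By (F1), it suffices to show that $\Sigma^2(H;\mathbb Q)$ is empty.

Suppose it contains $\chi$. By (F2), the chain complex of the classifying 2-complex with coefficients in $\Lambda_\chi(H)$ is acyclic. It is a finite complex of free modules, so it is contractible. It stays contractible after extending scalars along the natural map to the nonzero commutative ring $\Lambda_\chi(\mathbb Z^n)$. Its Euler characteristic is therefore zero, contrary to Proposition 4.1. ∎

**Lemma 5.2.** *Let $H$ be of type F, with an epimorphism $\pi\colon H\to\mathbb Z^n$. There is a group $G$ of type F with $G_{\rm ab}=\mathbb Z^n$ such that every $\chi\in S^{n-1}$ of finite depth $\ell$ on $H$ has depth $\ell+1$ on $G$.*

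*Proof.* First embed $H$ in a perfect group $\Gamma$ of type F. To do so, choose finitely many nontrivial generators of $H$; they have infinite order. Amalgamate each with a generator of its own copy of Higman's four-generator group, which is perfect and of type F [DV]. The resulting group $\Gamma$ is of type F and is generated by these perfect subgroups.

Put $P=\Gamma\times\mathbb Z^n$, and embed $H$ in $P$ by $h\mapsto(h,\pi(h))$. Let $P'$ be a second copy of $P$, and form the double
$$G=P*_HP'.$$
This group is of type F. Abelianising kills both copies of $\Gamma$ and, since $\pi$ is onto, identifies the two copies of $\mathbb Z^n$. So $G_{\rm ab}=\mathbb Z^n$, and the abelianisation map restricts to $\pi$ on $H$.

Let $\chi$ have depth $\ell$ on $H$. Choose a central element $z\in P$ with $\chi(z)>0$. Lemma 2.1, applied with $f(x)=zx$, shows that $\chi\in\Sigma^m(P)$ for all $m$. The same holds for $P'$. Since $\chi\in\Sigma^{\ell-1}(H)$, fact (F4) gives $\chi\in\Sigma^\ell(G)$.

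Now put $\Lambda=\Lambda_\chi(G)$. Because $z$ is central, multiplication by $1-z$ is a $P$-module endomorphism of $\Lambda$ that induces zero on $H_*(P;\Lambda)$. It is invertible, with inverse $\sum_{i\geq0} z^i$. So $H_*(P;\Lambda)=0$, and likewise $H_*(P';\Lambda)=0$. The Mayer–Vietoris sequence gives
$$H_{\ell+1}(G;\Lambda)\cong H_\ell(H;\Lambda).$$
Splitting supports into $H$ and $G\setminus H$ shows that $\Lambda_\chi(H)$ is a direct summand of the $H$-module $\Lambda$. By (F2), $H_\ell(H;\Lambda_\chi(H))\ne0$. Hence $H_{\ell+1}(G;\Lambda)\neq0$, and $\chi\notin\Sigma^{\ell+1}(G;\mathbb Q)$. Together with (F1), this shows that $\chi$ has depth $\ell+1$ on $G$. ∎

**Proof of Theorem B.** The first assertion was proved in Section 2.

Given $U_1\supseteq\dots\supseteq U_k$, let $H_j$ be the group that Lemma 5.1 associates with $U_j$. Map $H=H_1\times\dots\times H_k$ onto $\mathbb Z^n$ by the sum of the abelianisation maps. Put $\nu(\chi)=\#\{j:\chi\in U_j\}$. By additivity, each $\chi\in S^{n-1}$ has depth $k+\nu(\chi)$ on $H$.

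Apply Lemma 5.2 a total of $d-k+1\ge1$ times. This gives a group $G$ of type F with $G_{\rm ab}=\mathbb Z^n$, on which $\chi$ has depth $d+1+\nu(\chi)$. Thus
$$\chi\in\Sigma^m(G)\iff m\le d+\nu(\chi).$$
Since the $U_j$ are nested, for $1\le j\le k$ we have $\nu(\chi)\ge j$ exactly when $\chi\in U_j$. This proves the statement about chains. Taking $k=1$ and $d=m-1$ realises any effectively open set as $\Sigma^m$. ∎

**Proof of Corollary C.** Apply Theorem A or Theorem B to the following effectively open sets. For (c) and (d), use the criterion for kernels recalled in the introduction.

- (a) Take the complement of the set of directions of the vectors $(1,x)$, with $x$ in the middle-thirds Cantor set.
- (b) Take the stated disc. It is effectively open because it is open and the inclusion of a given $O(F)$ in it is a decidable statement about the real field.
- (c) We may assume $\varepsilon$ is rational. Enumerate the rational directions in $S^1$. Around the $j$-th one, for $j\geq1$, compute an open arc of length less than $2^{-j}\varepsilon$ whose endpoints are rational directions. Take the union of these arcs.
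- (d) Take the directions of all vectors $\pm(1,x)$ with $|x-j|<\frac12$ for some $j\in A$. ∎

**Remark.** Theorems A and B characterise each individual invariant $\Sigma^m$, and every finite chain of consecutive invariants in sufficiently high degrees. They do not characterise $\Sigma^\infty$ or the entire sequence $(\Sigma^m)_{m\geq1}$.
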